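\documentclass[a4paper,11pt]{amsart}
\usepackage[text={440pt,660pt},centering]{geometry}
\usepackage{amssymb,amsmath,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\a}{\mathbf{a}}
\newcommand{\ab}{\bar{\mathbf{a}}}
\newcommand{\K}{\mathscr{C}_\infty}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}
\DeclareMathOperator{\dist}{dist}

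\title[Monotonicity of diffusivity on percolation]{The diffusivity of supercritical Bernoulli percolation is increasing in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every sufficiently high dimension, the diffusivity of the random walk on the infinite cluster of Bernoulli bond percolation on $\Zd$ is strictly increasing on the whole supercritical interval. This holds for both the variable-speed and the constant-speed walk, and it answers in high dimensions a question of Heydenreich and van der Hofstad. The main step is a differential inequality of Aizenman--Barsky type for the conductivity, obtained by cutting branches at the junctions of the backbone. It relies on a polynomial rate of homogenization which is uniform in the dimension and holds down to the critical point.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
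\tableofcontents

\section{Introduction}

\subsection{Main result}
Let each edge $e$ of $\Zd$ be open ($\a(e)=1$) with probability $p$ and closed ($\a(e)=0$) otherwise, independently. Above the critical point $p_c$ there is a unique infinite cluster $\K$, of density $\theta(p)$. The \emph{variable-speed random walk} on $\K$ crosses each open edge at rate one. After diffusive rescaling it converges to $\sigma(p)$ times a standard Brownian motion \cite{DFGW,SS,BB,MP}. The \emph{constant-speed walk} and the discrete-time simple random walk satisfy the same theorem with another constant $\sigma_c(p)$; see \cite{ABDH}.

Heydenreich and van der Hofstad \cite[Open Problem~14.1]{HH} asked whether the diffusivity is monotone in $p$, and how it behaves near $p_c$. Gu and Zhao \cite{GZ} proved that it is infinitely differentiable on $(p_c,1]$, and presented this as a first step toward these questions. Gu, Hutchcroft and Li \cite{GHL} then answered the second question for $d\ge11$, by showing that $\sigma^2(p)\asymp(p-p_c)^2$. Neither result gives the sign of the derivative. No simple coupling argument is known, because new edges create dead ends as well as shortcuts, and dead ends slow the walk down.

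Our main theorem settles the monotonicity question in high dimensions.

\begin{thm}\label{thm.main}
There exist $d_0<\infty$ and $c>0$ such that for every $d\ge d_0$, the maps $p\mapsto\sigma(p)$ and $p\mapsto\sigma_c(p)$ are strictly increasing on $(p_c,1]$. Moreover,
\[
\frac{d}{dp}\log\sigma^2(p)\ge\frac{c}{p-p_c}\qquad\text{for all }p\in(p_c,1).
\]
\end{thm}

To our knowledge, monotonicity on the whole interval was not known in any dimension. We have not computed $d_0$, and the question remains open in low dimensions.

\subsection{A sketch of proof}

\subsubsection{Outline}
Let $\ab(p)$ be the effective conductivity, which is a scalar by symmetry. Let $\theta_2(p)$ be the probability that a given edge belongs to $\K$, given that it is open. Einstein's relation and a time change give
\begin{equation}\label{eq.Einstein}
\sigma^2=\frac{2\ab}{\theta},\qquad \sigma_c^2=\frac{\ab}{dp\,\theta_2};
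\end{equation}
see \cite{GZ,ABDH}. We must therefore compare the logarithmic derivatives of $\ab$ and $\theta$. Both blow up at $p_c$, and at the same rate, so the constants matter. We bound both in terms of $\mu:=2dp\,\theta(p)$.

\begin{thm}\label{thm.diff}
For every $\delta>0$ and $L>1$, the following holds for all large $d$ and all $p\in(p_c,Lp_c]$:
\[
\frac{p\,\ab'(p)}{\ab(p)}\ge\frac{4-\delta}{\mu}-1,\qquad\qquad
\frac{p\,\theta'(p)}{\theta(p)}\le\frac{2+\delta}{\mu}+1.
\]
\end{thm}

This gives the result near $p_c$, where $\mu$ is small. Away from $p_c$, a comparison with a branching process replaces the second inequality.

\subsubsection{The junction inequality}
The first inequality is modelled on those of Aizenman and Barsky \cite{AB} for $\theta$. Suppose that the cluster looks like a tree near each vertex, as in the Bethe lattice computation of Stinchcombe \cite{St}. Put $A=d\ab$. Let $\cE_v$ be the energy lost when the vertex $v$ is deleted, and $g_e$ the energy lost when the edge $e$ is closed. Write $\langle\cdot\rangle$ for averages per site. Russo's formula and the series law give
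\[
\Big\langle\sum_e g_e\Big\rangle=pA',\qquad\Big\langle\sum_v\cE_v\Big\rangle=A+pA'.
\]
Now cut one infinite branch at $v$, compute $\cE_v$ again, and sum over the choice of branch. Call the result $X_v$. An elementary inequality for star networks gives $4A\le\langle\sum_vX_v\rangle$. On the other hand, an extra infinite branch is attached to a vertex with intensity at most $\mu$. Hence $4A\le\mu(A+pA')$.

\subsubsection{New inputs}
The last step has the form of the BK inequality, but $\cE_v$ is neither monotone nor local. In addition, the energy might concentrate on the rare places where the cluster is not a tree. Both difficulties are removed by a rate of homogenization whose constants are polynomial in $(p-p_c)/p_c$ and uniform in $d$. Polynomial losses do no harm, since in high dimensions a long cycle has probability smaller than a very large power. Short cycles cannot be discarded. We group them into \emph{blobs}, which take the place of vertices.

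Several tools come from earlier work. The finite cluster estimate combines the method of Duminil-Copin and Tassion \cite{DCT} with a count of the contacts between a finite cluster and $\K$, in the spirit of \cite{Pete,HeHu,DERST}. The passage from cluster tails to isoperimetry follows Pete \cite{Pete}, and the level set bound on Green's function is of the kind used in \cite{LMS}. The variance bound for the corrector follows Gloria and Otto \cite{GO}. The bound on $\theta'$ is a supercritical analogue of the inequality of Barsky and Aizenman \cite{BA}.

\subsection{Organization of paper}
Section~\ref{sec.pre} collects notation and known results. Section~\ref{sec.finite} estimates finite clusters and Green's function, and Section~\ref{sec.rate} deduces the rate of homogenization. Section~\ref{sec.blob} describes the local geometry of the cluster. The two inequalities of Theorem~\ref{thm.diff} are proved in Sections~\ref{sec.junction} and~\ref{sec.theta}, and Theorem~\ref{thm.main} in Section~\ref{sec.end}.

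\section{Preliminaries}\label{sec.pre}

\subsection{Notations}
We write
\[
\lambda:=2dp,\qquad \mu:=\lambda\theta,\qquad \eps:=p/p_c-1.
\]
The cluster of $x$ is $\cC(x)$, and $\cC:=\cC(0)$. Degrees, the distance $\dist$, the balls $B(x,r)$ and geodesics all refer to the graph of open edges. A \emph{trail} is a walk with no repeated edge. The configuration $\a_e$ is $\a$ with $e$ closed. An open edge $e$ is \emph{live} if both its endpoints lie in the infinite cluster of $\a_e$. An edge of $\K$ which is not live is a bridge with a finite side.

Let $G$ be the Green's function of $-\nabla\cdot\a\nabla$ on $\K$, which is finite for $d\ge3$ \cite{GKZ}. Let $G_T:=(T^{-1}-\nabla\cdot\a\nabla)^{-1}$. We write $G^e$ and $G_T^e$ for the same functions in $\a_e$. If $x$ and $y$ lie in a finite connected subset of $\K$ which is attached to the rest by a single open edge, then
\begin{equation}\label{eq.dangling}
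G(y,x)\ge1.
\end{equation}
Indeed, a unit current crosses that edge, and the minimum principle applies.

For a stationary family of finite objects, such as edges or clusters, $\langle\sum f\rangle$ is the mean of the sum per lattice site. We use freely the mass-transport principle and the Harris and BK inequalities. Given $\K$ and its open edges, the edges which do not touch $\K$ are still independent with parameter $p$. We also use the identity
\begin{equation}\label{eq.flip}
\E[\a(e)f(\a_e)]=\tfrac{p}{1-p}\,\E[(1-\a(e))f(\a)].
\end{equation}
Finally, let $E$ be an increasing event which is always witnessed by at most $\ell$ open edges. Thinning a witness shows that
\begin{equation}\label{eq.thin}
\P_p[E]\le(p/q)^\ell\,\P_q[E]\qquad(q\le p).
\end{equation}

\subsection{Percolation}
Let $\D$ be the uniform law on the neighbours of $0$. Put $\tau_q(x):=\P_q[0\lr x]$, $\chi(q):=\sum_x\tau_q(x)$ and $\tau:=\tau_{p_c}$. The lace expansion of Hara and Slade \cite{HS}, together with \cite{AN}, gives the following; see also \cite{HH}. As $d\to\infty$ we have $1\le2dp_c\to1$. For large $d$ and all $q<p_c$,
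\begin{equation}\label{eq.IR}
0\le\hat\tau_q\le\frac{C}{1-\hat\D},\qquad \chi(q)\le\frac{C}{1-q/p_c},
\end{equation}
with $C$ independent of $d$. Moreover, for each $k$ and all $d$ large depending on $k$, we have $\int(1-\hat\D)^{-k}\le C_k$, for the uniform probability on the torus. Since $\int\hat\D^2=1/(2d)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq.polygon}
\sup_x\,\D*\tau^{*k}(x)\le C_kd^{-1/2}.
\end{equation}

For finite sets $S\subseteq W$, put
\[
\varphi_q(S,W):=q\sum_{u\in W,\ w\notin W,\ u\sim w}\P_q[S\lr u\text{ in }W].
\]
By \cite{DCT}, $\varphi_q(\{x\},W)\ge1$ for $q\ge p_c$, and the first of the following bounds holds:
\begin{equation}\label{eq.theta}
\frac{\eps}{1+\eps}\le\theta\le C\eps.
\end{equation}
The second bound is uniform in $d$ by a known entropy argument; see \cite{Hut}. Indeed, let $\eps\le\frac12$ and $q=(1-\eps)p_c$. By Jensen's inequality, $-\log(1-\theta(p))$ is at most the relative entropy of the law of $\cC$ under $\P_q$ with respect to its law under $\P_p$. This is at most $2d\chi(q)(p-q)^2/(p(1-p))\le C\eps$.

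The functions $\theta$ and $\theta_2$ are smooth on $(p_c,1]$ \cite[Section~8.7]{Gr}, and so is $\ab$ \cite{GZ}. Let $N$ be the number of open edges pivotal for $0\lr\infty$. Russo's formula gives
\begin{equation}\label{eq.Russo}
p\theta'=\E N\le\frac{\mu}{1-p}\,\E\big[|\cC|;|\cC|<\infty\big].
\end{equation}
For the inequality, apply \eqref{eq.flip} and condition on $\cC$. Each of its at most $2d|\cC|$ boundary edges leads to $\K$ with probability at most $\theta$.

\subsection{Homogenization}
For $\kappa\in[0,1]$ and $T\in[1,\infty]$, let $\mathbf c:=\a+\kappa p$ and
\[
A_{\kappa,T}:=\inf_\phi\E\Big[\frac12\sum_{y\sim0}\mathbf c(0y)\,|y+\phi(y)-\phi(0)|^2+\frac1T|\phi(0)|^2\Big].
\]
The infimum is over stationary square-integrable fields $\phi:\Zd\to\mathbb R^d$. We drop the index $\kappa$ when $\kappa=0$. The classical variational formula \cite{DFGW} says that $A:=A_\infty=d\ab$.

For $T<\infty$ the minimiser is $\phi_{\kappa,T}(x)=\mathbf E_x[X_\zeta]-x$. Here $X$ is the walk with rates $\mathbf c$, and $\zeta$ is an independent exponential time of mean $T$. Put $\Phi_{\kappa,T}(x):=x+\phi_{\kappa,T}(x)$. Closing an open edge $e=(x,y)$ has the effect
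\begin{equation}\label{eq.resolvent}
\Phi_T(\a_e)-\Phi_T(\a)=\nabla\Phi_T(e)\,\big(G_T^e(\cdot,y)-G_T^e(\cdot,x)\big),
\end{equation}
and the same formula holds for $\kappa>0$.

Let $J_T:=\a\nabla\Phi_T$, and write $\|J\|_s^s:=\sum_{y\sim0}\E|J(0,y)|^s$. By minimality,
\begin{equation}\label{eq.Cauchy}
\tfrac12\|J_T-J_{T'}\|_2^2\le A_T-A_{T'}\qquad(T\le T').
\end{equation}
The limit $J$ is the \emph{current}. It is divergence-free, has zero sum around open cycles, and vanishes off the live edges. Its energy is $\langle\sum_e|J(e)|^2\rangle=A$.

For a live edge $e=(x,y)$, let $\vartheta_e$ be the divergence-free flow of least energy with $\vartheta_e(e)=1$. Its energy is $1+R_e$, where
\[
R_e=G^e(x,x)+G^e(y,y)-2G^e(x,y).
\]
Letting $T\to\infty$ in \eqref{eq.resolvent} gives
\begin{equation}\label{eq.cut}
J(\a_e)=J-J(e)\vartheta_e.
\end{equation}
Closing an edge which is not live leaves $J$ unchanged. Put $g_e:=|J(e)|^2(1+R_e)$.

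On a finite torus and for $T<\infty$, closing $e$ lowers the minimal energy by exactly the analogue of $g_e$. Apply Russo's formula there and integrate in $p$. Then use Fatou's lemma, first as the torus grows and then as $T\to\infty$. This gives
\begin{equation}\label{eq.derivative}
pA'\ge\Big\langle\sum_{e\text{ live}}g_e\Big\rangle\ge A
\end{equation}
for almost every $p$. We only consider such $p$. Inequalities between derivatives then extend to all $p$ by continuity.

\subsection{Asymptotic convention}\label{sec.conv}
Except in Proposition~\ref{prop.tail} and Section~\ref{sec.end}, we work along an arbitrary sequence of pairs $(d,p)$ with $d\to\infty$, $p>p_c$, and $\eps$ bounded. Thus $\lambda$ is bounded and $p\to0$. Constants do not depend on the position in the sequence, and statements hold from some position on. Set
\[
\Lambda:=\max\{\eps^{-1},\log d\},\qquad n:=\lceil\eps^{-1}\rceil,\qquad m:=\max\{4,\lceil\eps^{-1/100}\rceil\},\qquad r:=10(n+m).
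\]
A number is \emph{negligible}, written $\negl$, if it is $O(\Lambda^{-k})$ for every $k$. An event is negligible if its probability is. A random variable $Y$ is negligible if $\E[|Y|\wedge1]$ is. It is \emph{moderate} if there is $C$ such that $\|Y\|_{L^s}\le C_s\Lambda^C$ for every $s$. In that case $\{|Y|>\Lambda^{C+1}\}$ is negligible.

\begin{lemma}\label{lem.trail}
Let $1\le\ell\le r$, and let $\pi_\ell$ be the supremum over $x$ of the probability that an open trail of length $\ell$ joins $0$ to $x$. For all $k$ and $s$,
\[
\pi_\ell\le C_kd^{-1/2}\ell^{-k},\qquad \big\||B(0,\ell)|\big\|_{L^s}\le C_s\ell^2.
\]
In particular, $\sum_{\ell=m}^r\pi_\ell$ is negligible.
\end{lemma}

\begin{proof}
Since $\eps r\le C$, \eqref{eq.thin} reduces the first bound to $p=p_c$. A trail of length $\ell\ge k$ can be cut at $k$ of its edges in $\binom\ell k$ ways. By BK and \eqref{eq.polygon}, we get $\binom\ell k\pi_\ell\le C_kd^{-1/2}$. For $\ell<k$, cut at one edge. For the second bound, use \eqref{eq.thin} with $q=(1-\frac1{2\ell})p_c$, and the tree-graph bound $\E_q|\cC|^s\le C_s\chi(q)^{2s-1}$ of \cite{AN}.
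\end{proof}

By mass transport and Cauchy--Schwarz, every event $E$ therefore satisfies
\begin{equation}\label{eq.spread}
\P[\text{the shift of $E$ to some vertex of $B(0,r)$ occurs}]\le Cr^2\,\P[E]^{1/2}.
\end{equation}

\section{Finite clusters and Green's function}\label{sec.finite}

The estimates of this section do not have the sharp power of $\eps$. What matters is that they are polynomial in $\eps$ and uniform in $d$.

\begin{prop}\label{prop.tail}
There is $c>0$ such that for all large $d$ and all $p\in(p_c,1)$,
\[
\E\big[\exp(\gamma|\cC|^{7/8});|\cC|<\infty\big]\le1,\qquad\text{where }\gamma:=\frac{c\,\eps^2}{1+\eps}\cdot\frac{|\log(1-p)|}{p}.
\]
\end{prop}

\begin{proof}
\step{Step 1: a lower bound for $\varphi$.}
Let $S\subseteq W$ be finite, and let $q<p_c$. Write $\cC(S)$ for the union of the clusters meeting $S$. By BK,
\[
\E_q|\cC(S)|\le|W|+\varphi_q(S,W)\chi(q).
\]
Apply Cauchy--Schwarz to $\#\{x\in S:x\lr z\}$, summed over $z$, and then use the tree-graph bound. This gives
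\[
\E_q|\cC(S)|\ge\frac{\chi(q)|S|^2}{\sum_{x,x'\in S}\tau_q*\tau_q(x-x')}.
\]
By \eqref{eq.IR} and H\"older's inequality, the denominator is at most $C(\int|\hat\one_S|^{16/7})^{7/8}\le C|S|^{9/8}$. Letting $q\uparrow p_c$, we get $\varphi_{p_c}(S,W)\ge c|S|^{7/8}$.

\step{Step 2: deterministic sets.}
Let $f(q)$ be the probability that $S$ is not connected to the boundary of a large box. As in \cite{DCT}, condition on the set $W$ of vertices which are not connected to that boundary. Russo's formula gives, for $q\ge p_c$,
\[
-f'(q)\ge f(q)\inf_W\varphi_q(S,W)/q\ge cf(q)|S|^{7/8}/p_c.
\]
With $p':=(p+p_c)/2$, it follows that $\P_{p'}[S\not\lr\infty]\le\exp(-c\eps|S|^{7/8})$.

Let $t(S)$ be the number of edges from $S$ to vertices which are connected to infinity outside $S$ at parameter $p'$. By Jensen's inequality,
\[
\P_{p'}[S\not\lr\infty]=\E(1-p')^{t(S)}\ge(1-p')^{\E t(S)}.
\]
Hence $\E t(S)\ge c\eps|S|^{7/8}/p$.

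\step{Step 3: sprinkling.}
Couple the parameters $p'$ and $p$ monotonically, and let $\K'$ be the infinite cluster at $p'$. Condition on $\K'$ and on the edges which do not touch it. The boundary edges of $\K'$ are then closed at $p$ independently, each with probability $\varrho:=(1-p)/(1-p')$. Let $t$ be the number of edges between $\K'$ and the $p$-cluster of $0$ in $\Zd\setminus\K'$. For $\cC$ to be finite, all these edges must be closed. Therefore $\E[\varrho^{-t};|\cC|<\infty]\le1$.

On the event $\{\cC=S\}$ we have $t=t(S)$, and $t(S)$ is independent of this event. Jensen's inequality gives $\sum_S\P[\cC=S]\varrho^{-\E t(S)}\le1$. It remains to note that $\log(1/\varrho)\ge\frac{\eps}{2(1+\eps)}|\log(1-p)|$.
\end{proof}

\begin{lemma}\label{lem.green}
The variables $|\cC|\one_{|\cC|<\infty}$ and $\|G(0,\cdot)\|_{\ell^2}\one_{0\in\K}$ are moderate.
\end{lemma}

\begin{proof}
The first claim follows from Proposition~\ref{prop.tail}, since $\gamma\ge c\eps^2$.

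\step{Step 1: isoperimetry.}
Consider the connected sets $S\ni0$ of the open graph with $|S|=\ell$. If such a set has at most $\ell^{4/5}$ open boundary edges, then closing them gives $\cC=S$. So one of them has this property with probability at most
\[
\P[|\cC|=\ell]\sum_{b\le\ell^{4/5}}\binom{2d\ell}{b}\Big(\frac p{1-p}\Big)^b\le\exp\big(-c\eps^2\ell^{7/8}+C\ell^{4/5}\log(2\ell)\big).
\]
The expected number of open trees of $\ell$ vertices containing $0$ is at most $(e\lambda)^\ell$. By a binomial bound, there is thus a constant $L$ such that one of the sets $S$ touches more than $L\ell$ open edges with probability at most $e^{-\ell}$.

Hence there is a moderate variable $\ell_0$ with the following property. Every finite connected $S\ni0$ with $|S|\ge\ell_0$ has at least $|S|^{4/5}$ open boundary edges, and touches at most $L|S|$ open edges.

\step{Step 2: level sets.}
Let $0\in\K$, and let $u$ be the Green's function with pole $0$, killed outside a large box. The nonempty sets $S_t:=\{u>t\}$ are connected and contain $0$. The energy of $u\wedge2t$ is at most $2t$. If $|S_{2t}|\ge\ell_0$, then the co-area formula and Cauchy--Schwarz give
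\[
t\,|S_{2t}|^{4/5}\le(L|S_t|)^{1/2}(2t)^{1/2}.
\]
Thus the finite number $M:=\sup\{t^{5/3}|S_t|:|S_t|\ge\ell_0\}$ satisfies $M^{8/5}\le CM$. We obtain $|S_t|\le\max\{\ell_0,Ct^{-5/3}\}$.

Since $|\nabla u|\le1$ on open edges, we also have $u(0)\le C\ell_0$. Integrating in $t$ gives $\|u\|_{\ell^2}^2\le C\ell_0^3$, uniformly in the box.
\end{proof}

\section{A polynomial rate of homogenization}\label{sec.rate}

\begin{prop}\label{prop.rate}
There are $C<\infty$ and $s>2$ such that for all $T\ge1$,
\[
\|J-J_T\|_2\le\Lambda^CT^{-1/8},\qquad\|J\|_s\le\Lambda^C,\qquad A\ge\Lambda^{-C}.
\]
\end{prop}

We first prove a rate for $\kappa>0$, where the equation is uniformly elliptic. We then compare with $\kappa=0$, by extending $\Phi_T$ from $\K$ to the whole lattice.

\begin{lemma}\label{lem.elliptic}
For $\kappa\in(0,1]$, we have $A_{\kappa,T}\le A_{\kappa,\infty}+C\kappa^{-2}T^{-1}$.
\end{lemma}

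\begin{proof}
The Hausdorff--Young and H\"older inequalities, with the bound on $\int(1-\hat\D)^{-3}$, give
\[
\|u\|_{\ell^3}^2\le C\sum_xu(x)(u-\D*u)(x)\le C\kappa^{-1}\sum_e\mathbf c(e)|\nabla u(e)|^2.
\]
Let $u$ be a Green's function for $\mathbf c$, with any mass and any configuration. Applying this bound to $u\wedge t$ gives $|\{u\ge t\}|\le(C/\kappa t)^{3/2}$. Hence $\|u\|_{\ell^2}^2\le C\kappa^{-2}$.

The field $\phi:=\phi_{\kappa,T'}$ has mean zero. Let $D_e\phi$ be its change when $e$ is opened. The Efron--Stein inequality, stationarity and \eqref{eq.resolvent} give
\[
\E|\phi(0)|^2\le p\sum_{e\ni0}\sum_x\E|D_e\phi(x)|^2\le C\kappa^{-2}\sum_{e\ni0}\E\big[\a(e)|\nabla\Phi_{\kappa,T'}(e)|^2\big]\le C\kappa^{-2}.
\]
Use $\phi$ as a test field for $A_{\kappa,T}$, and let $T'\to\infty$.
\end{proof}

For a field $h$ on $\Zd$, write $[h]_s^s:=p\sum_{y\sim0}\E|h(y)-h(0)|^s$.

\begin{lemma}[Extension]\label{lem.extension}
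Let $2<s\le3$. There is a field $\Psi$ which equals $\Phi_T$ on $\K$ and is constant on each finite cluster, such that $\Psi(x)-x$ is stationary and square-integrable, and
\[
[\Psi]_2\le\Lambda^{C(s)}\|J_T\|_s.
\]
\end{lemma}

\begin{proof}
\step{Step 1: averaging over contacts.}
Define measures $\nu_x$ on $\K$ as follows. For $x\in\K$ let $\nu_x:=\delta_x$. For $x\notin\K$ let
\[
\nu_x(z):=p\sum_{u\sim z,\ u\notin\K}\P[x\lr u\mid\K].
\]
The total mass of $\nu_x$ is at least $1$, for almost every $\K$. To see this, use $\varphi_p(\{x\},W)\ge1$, where $W$ is the part of $\Zd\setminus\K$ in a large box. The boundary of the box contributes nothing in the limit, because finite clusters have finite mean size.

Let $h(x)$ be the average of $\Phi_T$ under $\nu_x$. It depends only on $\K$ and its open edges, and $h(x)-x$ is stationary and square-integrable. Fix $t\in(2,s)$. By Jensen's inequality,
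\[
|h(x)-h(y)|^t\le\sum_{z,z'}\nu_x(z)\nu_y(z')|\Phi_T(z)-\Phi_T(z')|^t.
\]
For neighbours $x,y\notin\K$, the Harris inequality gives
\[
p\,\P[x\lr u\mid\K]\,\P[y\lr u'\mid\K]\le\P[xy\text{ is open and }u,u'\in\cC(x)\mid\K].
\]
If $y\in\K$, we use instead the pair $(u',z')=(x,y)$. For a finite cluster $S$, let $\ell_S$ be its number of open edges plus two. The edges with an endpoint outside $\K$ then contribute to $[h]_t^t$ at most
\begin{equation}\label{eq.contacts}
Cp^2\Big\langle\sum_S\ell_S\sum_{f\ne f'}|\Phi_T(z)-\Phi_T(z')|^t\Big\rangle.
\end{equation}
Here $f=uz$ and $f'=u'z'$ range over the edges from $S$ to $\K$.

\step{Step 2: opening the contacts.}
Let $\Phi^+$ and $J^+$ be the fields $\Phi_T$ and $J_T$ after $f$ and $f'$ have been opened. On the original cluster $\K$, the field $\Phi^+$ solves the equation for $\Phi_T$ with two extra sources, of sizes $|J^+(f)|$ and $|J^+(f')|$. Therefore
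\[
|\Phi_T(z)-\Phi_T(z')|\le C\big(1+G(z,z)+G(z',z')\big)\sum_e|J^+(e)|,
\]
where $e$ ranges over $f$, $f'$ and the open edges of $S$.

Let $\mathbb M$ be the measure $p^2\langle\sum_S\sum_{f\neq f'}\sum_e\ell_S^{-4}(\cdot)\rangle$. Then \eqref{eq.contacts} is at most $\mathbb M[W|J^+(e)|^t]$, where
\[
W:=C\ell_S^{t+4}\big(1+G(z,z)+G(z',z')\big)^t.
\]
Every moment of $W$ under $\mathbb M$ is bounded by a power of $\Lambda$. This follows from Lemma~\ref{lem.green}, by transporting mass to $f$ or $f'$ and using that $S$ has at most $\lambda|S|/p$ boundary edges.

Next, fix the opened configuration and a vertex. At most $\ell^2$ connected sets contain this vertex and have $\ell-2$ internal open edges and two open boundary edges. Indeed, such a set is determined by the two steps at which a fixed search from the vertex meets its boundary edges. So \eqref{eq.flip} and mass transport give $\mathbb M[|J^+(e)|^s]\le C\|J_T\|_s^s$. By H\"older's inequality, \eqref{eq.contacts} is at most $\Lambda^C\|J_T\|_s^t$.

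A closed edge with both endpoints in $\K$ is treated in the same way, by opening that single edge. On open edges of $\K$ we have $\nabla h=J_T$. Hence $[h]_t\le\Lambda^C\|J_T\|_s$.

\step{Step 3: flattening.}
Let $\Psi=h$ on $\K$. On each finite cluster, let $\Psi$ be the mean of $h$ over that cluster. Then $|\Psi(x)-h(x)|$ is at most the sum of $|\nabla h|$ over the open edges of $\cC(x)$. Given $\K$, an edge which does not touch $\K$ is open with probability $p$. Mass transport, H\"older's inequality and Lemma~\ref{lem.green} therefore give $\|\Psi(0)-h(0)\|_{L^2}\le\Lambda^C[h]_t$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.rate}]
The environment seen from the walk is stationary. Hence $\|\phi_T(0)\|_{L^8}\le CT$, and so $\|J_T\|_4\le CT$. We also have $\|J_T\|_2^2\le2A_T\le C$. By interpolation and Lemma~\ref{lem.extension}, with $s$ close to $2$,
\begin{equation}\label{eq.Psi}
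1\le\lambda\le[\Psi]_2^2\le\Lambda^CT^{1/20}A_T^{1/2}.
\end{equation}
The lower bound is Jensen's inequality, since $\E[\Psi(y)-\Psi(0)]=y$.

Testing with $\Psi$ gives $A_{\kappa,\infty}\le A_T+\kappa\Lambda^CT^{1/20}$. We apply this with $2T$ in place of $T$, and take $\kappa=T^{-1/3}$. By Lemma~\ref{lem.elliptic},
\[
A_T\le A_{\kappa,T}\le A_{2T}+\Lambda^CT^{-1/4}.
\]
Summing over dyadic scales gives $A_T-A\le\Lambda^CT^{-1/4}$. With \eqref{eq.Cauchy}, this is the first claim.

For the second claim, interpolate between the $L^2$ and $L^4$ bounds on $J_{2T}-J_T$, and sum over dyadic $T$. For the third, \eqref{eq.Psi} gives $A_T\ge\Lambda^{-C}T^{-1/10}$, and we take $T$ to be a large power of $\Lambda$.
\end{proof}

By H\"older's inequality, we obtain the following rule, which we use repeatedly:
\begin{equation}\label{eq.discard}
\text{if $E$ is a negligible event, then }\E\Big[\sum_{e\ni0}|J(e)|^2;E\Big]=\negl.
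\end{equation}

\section{Local geometry of the cluster}\label{sec.blob}

\subsection{Explorations}
An \emph{exploration from $y$} starts with only $y$ discovered. At each step it reveals an edge at a discovered vertex. If that edge is open, its other endpoint becomes discovered. Extra randomness is allowed. The exploration has \emph{size} $V$ if it discovers at most $V$ vertices. A walk can be run as an exploration, by revealing an edge when its clock rings.

\begin{lemma}[Avoidance]\label{lem.avoid}
Let $Z$ be a deterministic finite set, and consider an exploration from $y$ of size $V$. The probability that $\dist(y,Z)\ge m$, and that some discovered vertex is within distance $m$ of $Z$, is at most $V|Z|\pi_m$. The same holds for percolation on any subgraph of $\Zd$.
\end{lemma}

\begin{proof}
Let $z$ be the first discovered vertex within distance $m$ of $Z$. Then $\dist(z,Z)=m$. When $z$ is discovered, every revealed edge has an endpoint at distance more than $m$ from $Z$. So a geodesic from $z$ to $Z$ uses only unrevealed edges. For each of the at most $V$ discoveries, the conditional probability of such a path is at most $|Z|\pi_m$.
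\end{proof}

\begin{lemma}[Approximate BK inequality]\label{lem.BK}
Let $Y\in[0,\Lambda^C]$ be determined by an exploration from $0$ of size $\Lambda^C$. Then, uniformly in $w$,
\[
\E\big[Y;\,w\in\K,\ \dist(0,w)\ge m\big]\le\theta\,\E Y+\negl.
\]
\end{lemma}

\begin{proof}
Let $Z$ be the discovered set. By Lemma~\ref{lem.avoid}, we may assume that $\dist(w,Z)>m$. Condition on the exploration, and search the cluster of $w$ in the unrevealed edges until $V$ vertices are found. Here $V$ is a power of $\Lambda$ such that $\P[|\cC|\ge V]=\theta+\negl$. If $w\in\K$, then the search either finds $V$ vertices or meets $Z$. The first case has conditional probability at most $\theta+\negl$. The second is negligible, by Lemma~\ref{lem.avoid} again.
\end{proof}

\begin{lemma}[Decoupling]\label{lem.decouple}
Uniformly in $x$ and $y$, the variable
\[
\one\{y\in\K,\ \dist(x,y)\ge m\}\max_{z\in B(x,m)}G(y,z)
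\]
is negligible.
\end{lemma}

\begin{proof}
For $y,z\in\K$, the resolvent identity gives
\begin{equation}\label{eq.GT}
0\le(G-G_T)(y,z)\le T^{-1}\|G(y,\cdot)\|_{\ell^2}\|G(z,\cdot)\|_{\ell^2}.
\end{equation}
By Lemma~\ref{lem.green} and \eqref{eq.spread}, this is at most $\Lambda^C/T$ for all $z\in B(x,m)$, outside a negligible event.

Next, $G_T(y,z)$ is at most $T$ times the probability that the walk from $y$ meets $B(x,m)$ before time $\zeta$. This walk makes $\lambda T$ jumps on average. By Lemma~\ref{lem.avoid}, the maximum of $G_T(y,z)$ has mean at most $T(V\pi_m+\lambda T/V)$ on the event $\{\dist(x,y)\ge m\}$, for every $V$. Take $T$, and then $V$, to be large powers of $\Lambda$.
\end{proof}

\subsection{Blobs}
An open edge is \emph{short} if it lies on an open closed trail of length at most $m$. The other open edges are \emph{links}. A \emph{blob} is a connected component of the graph of short edges, and may be a single vertex. We write $v(x)$ for the blob of $x$. Closing a link $e=xy$ changes no blob, and $\dist(x,y)\ge m$ in $\a_e$.

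Consider the following condition at a vertex $o$.
\begin{itemize}
\item[(T1)] No open closed trail with length in $(m,r]$ meets $B(o,r)$.
\end{itemize}
Its failure is negligible, by Lemma~\ref{lem.trail} and \eqref{eq.spread}. It has two consequences for the blobs meeting $B(o,2n)$.

First, any two vertices of such a blob lie on a common closed trail of length at most $m$. Indeed, two such trails with a common vertex form a $2$-edge-connected graph with at most $2m$ edges. Any two vertices of that graph lie on a closed trail, which has length at most $m$ by (T1). The claim follows by induction. In particular, these blobs have diameter at most $m/2$.

Second, no cycle of length at most $r$ near $o$ contains a link. So a path from $o$ of length at most $2n$ is a geodesic if and only if it visits each blob in one piece, along a shortest route in that blob.

We need to know that blobs are sparse along every geodesic. A similar bound will be needed for the weight
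\[
U(b):=\sum_{z\in B(b,m)}\Theta(z-b),\qquad \Theta(x):=p\sum_{w\sim0}\P[\dist(w,x)\le m].
\]
Note that $\Theta\le C\,\D*\tau$ by \eqref{eq.thin}, and that $\sum_x\Theta(x)\le Cm^2$.

\begin{lemma}\label{lem.LLN}
Fix $\eta>0$. Outside a negligible event, every geodesic $\omega$ from $0$ of length at most $2n$ satisfies
\begin{equation}\label{eq.LLN}
\sum_{v\text{ meeting }\omega}(|v|-1)\le\eta n,\qquad\sum_{b\in\omega}U(b)\le\eta n.
\end{equation}
\end{lemma}

\begin{proof}
We may assume (T1) at $0$, and that $|B(b,m)|\le\Lambda^{1/10}$ for all $b\in B(0,r)$. Both sums are weighted counts of pairs $(b,z)$ with $b\in\omega$ and $z\in B(b,m)$. In the first sum, $b$ is the vertex at which $\omega$ enters a blob, $z$ is another vertex of that blob, and the weight is $1$. In the second sum, the weight is $\Theta(z-b)$. Each $b$ carries total weight at most $C\Lambda^{1/10}$.

Let $j:=1$ if $\Lambda=\log d$, and $j:=\lceil\Lambda^{1/2}\rceil$ otherwise. Consider the sequences $(b_i,z_i)_{i\le j}$ in which the $b_i$ are in order along $\omega$ and more than $4m$ apart. Give such a sequence the product of its weights. If one of the bounds \eqref{eq.LLN} fails, then the corresponding sequences have total weight at least $(\eta n/2)^j/j!$. For $j>1$ this uses that $jm\Lambda^{1/10}=o(n)$.

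Each sequence gives edge-disjoint open connections, using at most $Cn$ edges in total.
\begin{itemize}
\item For the first sum, take a short closed trail through $b_i$ and $z_i$. Follow a path in the blob from the exit point of $\omega$ until it first hits this trail, at $c_i$. The points $b_i,z_i,c_i$ are joined in a triangle, and $c_i$ is joined to $b_{i+1}$.
\item For the second sum, let $c_i$ be the first vertex of $\omega$ on a geodesic from $z_i$ to $b_i$. Cut $\omega$ at the points $b_i$ and $c_i$. The connections from $b_i$ to $c_i$ and from $c_i$ to $z_i$ form a triangle with the weight $\Theta(z_i-b_i)$.
\end{itemize}
In both cases we get a chain, starting at $0$, of $j$ free connections and $j$ triangles. Apply \eqref{eq.thin} with $q=(1-\frac j{2n})p_c$, at a cost $C^j$, and then BK. Each free connection sums to $\chi(q)\le Cn/j$. Each triangle sums to at most $C\,\D*\tau^{*3}(0)\le Cd^{-1/2}$.

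The expected total weight of all sequences on all geodesics is thus at most $(Cnd^{-1/2}/j)^j$. By Markov's inequality, the probability of failure is at most $(Cd^{-1/2}/\eta)^j$. This is negligible for both choices of $j$.
\end{proof}

\begin{definition}
Fix $\eta\in(0,\frac14)$, a large constant $C_0$, and a negligible number $\eta_0$. A vertex $o$ is \emph{tame} if it satisfies (T1) and the following.
\begin{itemize}
\item[(T2)] We have $|B(o,r)|\le\Lambda^{C_0}$. For each live edge $e=(x,y)$ at $o$, with either orientation, $\|G^e(y,\cdot)\|_{\ell^2}\le\Lambda^{C_0}$. If $e$ is also a link, then $G^e(y,z)\le\eta_0$ for all $z$ within distance $m$ of $x$ in $\a_e$.
\item[(T3)] Every geodesic from $o$ of length at most $2n$ satisfies \eqref{eq.LLN}.
\end{itemize}
A blob is tame if all its vertices are tame.
\end{definition}

By Lemmas~\ref{lem.green}, \ref{lem.decouple} and~\ref{lem.LLN}, together with \eqref{eq.flip} and \eqref{eq.spread}, we can choose $C_0$ and $\eta_0$ so that \emph{the event that $v(0)$ is not tame is negligible}.

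\section{The junction inequality}\label{sec.junction}

\subsection{The network around a blob}
Let $v$ be a tame blob, with live links $e_j=(x_j,y_j)$ for $1\le j\le k$, oriented away from $v$. Put $r_j:=G^{e_j}(y_j,y_j)$ and $J_j:=J(e_j)$. For $i\in\mathbb R^k$ with $\sum_ji_j=0$, let $\cQ(i)$ be the least energy of a divergence-free flow equal to $i_j$ on each $e_j$. Let $I(i)$ be the least energy of the part of such a flow inside $v$. Quadratic forms are applied to the $\mathbb R^d$-valued current coordinate by coordinate, and the results are summed. Define
\[
\cE_v:=\cQ\big((J_j)_j\big),\qquad\Sigma_v:=\sum_jg_{e_j},\qquad X_v:=\sum_j\cE_v(\a_{e_j}).
\]
These all vanish if $k=0$. The case $k=1$ cannot occur, because $\vartheta_{e_1}$ is divergence-free. Since $J$ has zero sum around cycles, $I((J_j)_j)$ is the energy of $J$ inside $v$.

\begin{lemma}\label{lem.star}
For every tame blob,
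\begin{equation}\label{eq.form}
\cQ(i)=I(i)+\sum_j(1+r_j)i_j^2+\negl\cdot|i|^2.
\end{equation}
Moreover:
\begin{enumerate}
\item $X_v=k\cE_v-\Sigma_v$, and $\cE_v=g_{e_1}=g_{e_2}$ if $k=2$;
\item $\Sigma_v\le(2+\negl)\cE_v$;
\item $\cE_v-\frac12\Sigma_v\le\frac14X_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step{Step 1: the form.}
Let $H$ be the open graph with the vertices of $v$ removed, and let $u_j$ be the restriction of $G^{e_j}(y_j,\cdot)$ to $H$. By (T2), $u_j(y_l)=r_j\one_{j=l}+\negl$. The flow $-\nabla u_j$ in $H$ has a unit source at $y_j$, and negligible sources at the other points $y_l$. It has no further source. Indeed, a link of $v$ which is not live could carry current only if $e_j$ lay on its finite side, and \eqref{eq.dangling} and (T2) exclude this.

Since $k\le\Lambda^{C_0}$, for each $i$ we can find coefficients $\alpha_j=i_j+\negl\cdot|i|$ such that $u:=\sum_j\alpha_ju_j$ has exactly the sources $i_j$. The function $u$ is a limit of finitely supported functions, both pointwise and in energy. So $-\nabla u$ has the least energy among the flows in $H$ with these sources. That energy is
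\[
\sum_ji_ju(y_j)=\sum_jr_ji_j^2+\negl\cdot|i|^2.
\]
This proves \eqref{eq.form}.

\step{Step 2: cutting a link.}
On the links of $v$, the flow $\vartheta_{e_j}$ minimises $\cQ$ subject to $i_j=1$, and the minimum is $1+R_{e_j}$. So it is $\cQ$-orthogonal to the hyperplane $\{i_j=0\}$. By \eqref{eq.cut} and Pythagoras' theorem, $\cE_v(\a_{e_j})=\cE_v-g_{e_j}$. If $k=2$, the hyperplane is $\{0\}$. This proves (1).

\step{Step 3: proof of (2).}
By \eqref{eq.form}, we may replace $\cQ$ by $I(i)+\sum_j(1+r_j)i_j^2$. This is the energy of the finite network obtained by attaching to $v$ a resistor $1+r_j$ at each $x_j$. Reduce this network to its $k$ terminals. We get conductances $c_{jl}\ge0$, and we put $c_j:=\sum_{l\neq j}c_{jl}$. The least energy subject to $i_j=1$ is $1/c_j$.

Let $\psi_j$ be terminal potentials which produce the currents $J_j$, so that $J_j=\sum_lc_{jl}(\psi_j-\psi_l)$. By Cauchy--Schwarz, $|J_j|^2/c_j\le\sum_lc_{jl}|\psi_j-\psi_l|^2$. The sum of the right side over $j$ is twice the energy.

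\step{Step 4: proof of (3).}
By (1), the claim is equivalent to $(4-k)\cE_v\le\Sigma_v$. This is an equality for $k=2$, and is trivial for $k\ge4$. For $k=3$, every quadratic form on the plane $\sum_ji_j=0$ can be written as $\sum_j\rho_ji_j^2$. The coefficients of $I$ are nonnegative, by the triangle inequality for resistances. So those of $\cQ$ are positive, by \eqref{eq.form}. Hence $g_{e_j}\ge\rho_j|J_j|^2$, and summing gives $\Sigma_v\ge\cE_v$.
\end{proof}

\subsection{Proof of the inequality}
With all sums taken over tame blobs, let
\[
\sF:=\Big\langle\sum_v\cE_v\Big\rangle,\qquad\sS:=\frac12\Big\langle\sum_v\Sigma_v\Big\rangle,\qquad\sX:=\Big\langle\sum_vX_v\Big\rangle.
\]
On a tame blob, each summand is at most $\Lambda^C$ times the energy of $J$ on the edges touching $v$. So \eqref{eq.discard} and \eqref{eq.spread} allow us to discard negligible events.

\begin{prop}\label{prop.junction}
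With $C$ independent of $\eta$, and for $\eta$ small enough,
\begin{equation}\label{eq.three}
\sF\le(1+o(1))(A+pA'),\qquad 4A\le(1+o(1))\sX,\qquad\sX\le(1+C\eta)\mu\sF.
\end{equation}
Consequently, $pA'/A\ge(4-o(1))/\mu-1$.
\end{prop}

\begin{proof}
\step{Step 1: the series law.}
Put $r_j':=G^{e_j}(x_j,x_j)$. By (T2), $R_{e_j}=r_j+r_j'+\negl$. So by \eqref{eq.form}, up to a negligible multiple of the energy of $J$ on the links,
\[
\cE_v-\tfrac12\Sigma_v=\sum_{e\text{ inside }v}|J(e)|^2+\sum_j\frac{1+r_j-r_j'}2\,|J_j|^2.
\]
The terms $r_j-r_j'$ cancel between the two ends of a link. Therefore $\sF-\sS=A+\negl$. We have $\sS\le pA'$ by \eqref{eq.derivative}, and $\sF-\sS\le\sX/4$ by Lemma~\ref{lem.star}(3). Since $A\ge\Lambda^{-C}$, the first two bounds in \eqref{eq.three} follow. We also get $\mu\sF\ge\Lambda^{-C}$.

\step{Step 2: locality.}
Let $Y:=\cE_{v(0)}\one\{v(0)\text{ is tame}\}$. We claim that for every $l$, there is $\hat Y$ as in Lemma~\ref{lem.BK} with $\E|Y-\hat Y|\le\Lambda^{-l}$. By Proposition~\ref{prop.rate}, the norm of $Y$ in some $L^{1+c}$ is at most $\Lambda^C$. By truncation, it is thus enough to approximate $Y$ within $\Lambda^{-l}$ outside an event of probability $\Lambda^{-l}$, for every $l$.

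Outside a negligible event, $v(0)$ and its links can be read from $B(0,2m)$, and by \eqref{eq.form},
\[
Y=(1+\negl)\Big(\sum_{e\text{ inside }v(0)}|J(e)|^2+\sum_{\text{links }e=(x,y)}\big(1+G^e(y,y)\wedge\Lambda^{C_0}\big)|J(e)|^2\Big).
\]
Here links which are not live contribute zero. By Proposition~\ref{prop.rate}, \eqref{eq.GT} and \eqref{eq.spread}, we may replace $J$ by $J_T$ and $G^e$ by $G_T^e$, where $T$ is a large power of $\Lambda$.

Now $\phi_T(x)$ is the mean displacement at time $\zeta$ of the walk from $x$. Similarly, $G_T^e(y,y)/T$ is the probability that the walk in $\a_e$ from $y$ is at $y$ at time $\zeta$. The number of jumps of these walks has annealed second moment at most $CT^2$. We can therefore estimate both quantities, to the required accuracy, by averaging over polynomially many independent walks. Reveal $B(0,2m)$, run these walks, and stop if more than a suitable power of $\Lambda$ vertices are discovered. This exploration determines $\hat Y$.

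\step{Step 3: attaching a branch.}
By mass transport, $\sX$ is the expectation of the sum of $\cE_{v(0)}(\a_{0w})$ over the live links $0w$, on the event that $v(0)$ is tame. By \eqref{eq.flip}, we may also require $v(0)$ to be tame in $\a_{0w}$, at a negligible cost. In $\a_{0w}$ we have $w\in\K$ and $\dist(0,w)\ge m$. So \eqref{eq.flip}, Step~2 and Lemma~\ref{lem.BK} give
\begin{equation}\label{eq.attach}
\begin{split}
\sX&\le\frac p{1-p}\sum_{w\sim0}\E\big[Y;\,w\in\K,\ \dist(0,w)\ge m\big]+\negl\\
&\le\frac\mu{1-p}\Big\langle\sum_v|v|\,\cE_v\Big\rangle+\negl.
\end{split}
\end{equation}

\step{Step 4: removing the factor $|v|$.}
For a tame blob with $k\ge3$, Lemma~\ref{lem.star} gives $\cE_v+\Sigma_v\le CX_v$, and (T3) gives $|v|-1\le\eta n$. These blobs contribute at most $C\eta n\sX$ to $\langle\sum_v(|v|-1)\cE_v\rangle$.

The tame blobs with $k=2$ form maximal chains $\mathcal H$, in which consecutive blobs share a live link. Chains are finite, since $\K$ is transient. By Lemma~\ref{lem.star}(1), $\cE_v$ has a constant value $g_{\mathcal H}$ along a chain, and this is also the value of $g_e$ on its end links.

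Any $n$ consecutive blobs of a chain are visited by a geodesic of length at most $2n$. Otherwise the first $2n$ steps of the shortest route through them would contain more than $n$ short edges, contrary to (T3). Applying (T3) to each group of $n$ blobs, we get
\[
\sum_{v\in\mathcal H}(|v|-1)\le\eta(|\mathcal H|+n).
\]
Clearly $\langle\sum_{\mathcal H}|\mathcal H|g_{\mathcal H}\rangle\le\sF$. Each chain ends at a tame blob with $k\ge3$, or at a blob which is not tame. Hence $\langle\sum_{\mathcal H}g_{\mathcal H}\rangle\le C\sX+\negl$. Altogether,
\[
\Big\langle\sum_v|v|\,\cE_v\Big\rangle\le(1+\eta)\sF+C\eta n\sX+\negl.
\]
We have $\mu n\le C$ by \eqref{eq.theta}. So for small $\eta$, the term with $\sX$ can be absorbed in \eqref{eq.attach}. This proves the third bound in \eqref{eq.three}. The last claim follows because $\eta$ is arbitrary.
\end{proof}

\section{The derivative of the connection probability}\label{sec.theta}

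\begin{prop}\label{prop.theta}
We have $p\theta'/\theta\le(2+o(1))/\mu+1$.
\end{prop}

\begin{proof}
On the event $\{N\ge1\}$, let $f^*$ be the last pivotal edge for $0\lr\infty$. Let $S$ be the cluster of $0$ after closing $f^*$, and put $S=\emptyset$ when $N=0$. The outer endpoint $z^*$ of $f^*$ has two edge-disjoint paths to infinity outside $S$. Let $\mathcal P\subseteq S$ be the set of far endpoints of the other $N-1$ pivotal edges.

All the vertices of $S$ define the same set $S$. Also $\P[|S|=\ell]\le C\ell\,\P[|\cC|=\ell]$ by \eqref{eq.flip}, so $|S|$ is moderate. By mass transport, the event that $S$ contains a vertex which is not tame is negligible.

\step{Step 1: adding a second arm.}
Take $b\in\mathcal P$, and a closed edge $bw$ with $w\in\K\setminus S$. Open this edge. The pivotal edge ending at $b$ stays pivotal. It becomes the last one, because no single edge now separates $b$ from infinity. So the new configuration determines $b$.

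Fix two edge-disjoint self-avoiding paths from $b$ to infinity in the new configuration. One of them must begin with $bw$. Hence there are at most two possibilities for $w$. By \eqref{eq.flip},
\[
2\theta\ge p\,\E\sum_{b\in\mathcal P}\#\{w\sim b:\ w\in\K\setminus S,\ bw\ne f^*\}.
\]
Given $S$ and the edges touching it, the other edges are conditioned only on an increasing event at $z^*$. Let $\theta_S(w)$ be the probability that $w$ is connected to infinity outside the fixed set $S$, with $\theta_S=0$ on $S$. The Harris inequality gives
\begin{equation}\label{eq.second}
2\theta\ge\E\sum_{b\in\mathcal P}\Big(p\sum_{w\sim b}\theta_S(w)-p\theta\Big).
\end{equation}

\step{Step 2: the cost of avoiding a set.}
We claim that for every deterministic $S$ with $|S|\le\Lambda^C$,
\begin{equation}\label{eq.deplete}
\theta_S(w)\ge\theta-\theta\sum_{z\in S}\P[\dist(w,z)\le m]-\negl.
\end{equation}
This is clear for $w\in S$. Otherwise, let $\cC'$ be the cluster of $w$ outside $S$. Closing all the edges which touch $S$ shows that
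\[
\P[V<|\cC'|<\infty]\le e^{C|S|}\,\P[V<|\cC|<\infty].
\]
By Proposition~\ref{prop.tail}, this is negligible when $V$ is a large power of $\Lambda$.

Suppose now that $w\in\K$ and $|\cC'|\le V$. Then some $z\in S$ is joined to $\cC'$ by an open edge, and is connected to infinity outside $\cC'$. If the distance from $w$ to $z$ in $\cC'\cup\{z\}$ is at most $m$, then BK gives the term $\theta\,\P[\dist(w,z)\le m]$. The other case has probability at most $(V+1)\pi_m$, by Lemma~\ref{lem.avoid} in the graph with $S\setminus\{z\}$ removed. Summing over $z$ proves \eqref{eq.deplete}.

\step{Step 3: summing along the geodesic.}
Since $\theta\ge\Lambda^{-C}$, \eqref{eq.second} and \eqref{eq.deplete} give
\begin{equation}\label{eq.sum}
2\ge(\lambda-p)\,\E|\mathcal P|-\E\sum_{b\in\mathcal P}\sum_{z\in S}\Theta(z-b)-\negl.
\end{equation}
By mass transport, the terms with $\dist(b,z)>m$ contribute at most
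\[
\sum_z\Theta(z)\,\E\big[|S|;\,z\in S,\ \dist(0,z)>m\big].
\]
This is negligible, by \eqref{eq.dangling} and Lemma~\ref{lem.decouple}. The remaining terms sum to at most $\sum_{b\in\mathcal P}U(b)$.

Assume that all the vertices of $S$ are tame. Let $\omega$ be a geodesic from $0$ to $f^*$, of length $\ell$. It contains $\mathcal P$. Every link of $\omega$ is pivotal, since by \eqref{eq.dangling} and (T2) no link lies on a cycle in $S$. Cut $\omega$ into pieces of length $2n$ and apply (T3). We find that $\omega$ has at most $\eta(\ell+n)$ short edges, so that $\ell\le2(N+n)$. In the same way,
\[
\sum_{b\in\mathcal P}U(b)\le\eta(\ell+n)\le3\eta(N+n).
\]
Now $\E|\mathcal P|\ge\E N-\theta$, and $n\,\P[N\ge1]\le n\theta\le C$. So \eqref{eq.sum} gives
\[
(\lambda-p-3\eta)\,\E N\le2+\mu+C\eta+\negl.
\]
Since $\E N=p\theta'$, $\mu$ is bounded and $\eta$ is arbitrary, the proposition follows.
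\end{proof}

\section{Conclusion}\label{sec.end}

\begin{proof}[Proof of Theorem~\ref{thm.diff}]
Propositions~\ref{prop.junction} and~\ref{prop.theta} hold along every sequence as in Section~\ref{sec.conv}. If the theorem failed for arbitrarily large $d$, the failures would form such a sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Put
\[
\rho:=pA'/A,\qquad\beta:=p\theta'/\theta,\qquad\beta_2:=p\theta_2'/\theta_2.
\]
By \eqref{eq.Einstein}, $p(\log\sigma^2)'=\rho-\beta$ and $p(\log\sigma_c^2)'=\rho-1-\beta_2$. By \eqref{eq.theta}, $p\theta\le C(p-p_c)$. It is therefore enough to show that along every sequence with $d\to\infty$ and $p\in(p_c,1)$,
\begin{equation}\label{eq.goal}
\liminf\theta\,(\rho-\beta)>0,\qquad\text{and}\qquad\rho>1+\beta_2\ \text{ eventually}.
\end{equation}
We may assume that $\eps$ converges in $[0,\infty]$.

Fix an edge $xy$, and let $\P'$ be the law with this edge closed. Then $\theta_2=\P'[\{x,y\}\lr\infty]\ge\theta$. As in \eqref{eq.Russo},
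\begin{equation}\label{eq.Russo2}
p\theta_2'\le\frac\mu{1-p}\,\E'\big[|\cC(x)\cup\cC(y)|;\ \text{both are finite}\big].
\end{equation}

\step{Case 1: $\eps\to0$.}
Here $\mu\to0$. By Propositions~\ref{prop.junction} and~\ref{prop.theta}, $\mu\rho\ge4-o(1)$ and $\mu\beta\le2+o(1)$. This gives the first part of \eqref{eq.goal}.

An edge which is pivotal for $\{x,y\}\lr\infty$ is pivotal for $x$ or for $y$. Hence $\theta_2'\le2\theta'/(1-p)$. Next, $\P'[x\in\K]\ge\theta/(1+p)$. We also have
\[
(1-p)\,\P'[x,y\in\K]\le\theta^2+\negl+C\theta\,\tau*\tau(y-x)=o(\theta).
\]
The first two terms bound the case $\dist(x,y)\ge m$, by Lemma~\ref{lem.BK}. The last term bounds the case $\dist(x,y)<m$, by BK and \eqref{eq.thin}, and it is $o(\theta)$ by \eqref{eq.polygon}. So $\theta_2\ge(2-o(1))\theta$. It follows that $\mu\beta_2\le2+o(1)$, which gives the second part of \eqref{eq.goal}.

\step{Case 2: $\eps$ has a limit in $(0,\infty)$.}
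The clusters of $x$ and $y$ under $\P'$ converge locally to independent Poisson branching processes of mean $\lim\lambda>1$. Proposition~\ref{prop.tail} gives uniform integrability of the sizes of finite clusters. So $\theta$, $\theta_2$ and the expectations in \eqref{eq.Russo} and \eqref{eq.Russo2} converge to their branching process values.

We now write $\lambda,\theta,\mu$ for the limits. Then $1-\theta=e^{-\mu}$, and the dual mean is $\lambda^*=\lambda e^{-\mu}=\mu/(e^\mu-1)$. We obtain
\[
\limsup\beta\le\frac{\lambda^*}{1-\lambda^*}=\frac\mu{e^\mu-1-\mu}=:b(\mu)<\frac2\mu,\qquad
\limsup\beta_2\le\frac{2b(\mu)}{e^\mu+1}<\frac{2b(\mu)}{2+\mu}.
\]
By \eqref{eq.derivative} and Proposition~\ref{prop.junction}, $\liminf\rho\ge\max\{1,4/\mu-1\}\ge2/\mu$. This proves the first part of \eqref{eq.goal}. It also proves the second part when $\mu\le\sqrt2$, because then $4/\mu-2\ge4/(\mu(2+\mu))$.

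For $\mu>\sqrt2$ we have $b(\mu)<1$, and we need one more bound on $\rho$. In the present case $m$ is bounded and $\Lambda=\log d$. So by Lemma~\ref{lem.trail}, $v(0)$ is a single vertex outside a negligible event. Let $k_z$ be the number of live edges at $z$. The flow $\vartheta_e$ is divergence-free at both ends of $e=zz'$, so
\begin{equation}\label{eq.NW}
R_e\ge\frac1{k_z-1}+\frac1{k_{z'}-1}.
\end{equation}
By \eqref{eq.derivative} and Cauchy--Schwarz,
\begin{equation}\label{eq.CS}
(\rho-1)A\ge\frac{(2A)^2}{M},\qquad M:=\E\Big[(k_0-1)\sum_{e\ni0}|J(e)|^2\Big].
\end{equation}
For a tame blob $v$ consisting of one vertex, $\sum_j|J_j|^2\le\cE_v$. Also $(k-1)\cE_v\le X_v+(1+\negl)\cE_v$, by Lemma~\ref{lem.star}. So \eqref{eq.three} gives
\[
M\le\sX+\sF+\negl\le(1+\mu+C\eta)(1+\rho)A.
\]
Hence $\liminf\rho^2\ge1+4/(1+\mu)$. This implies $\liminf(\rho-1)\ge2/(2+\mu)>\limsup\beta_2$.

\step{Case 3: $\eps\to\infty$.}
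In Proposition~\ref{prop.tail} we now have $\gamma\ge c\lambda(1+|\log(1-p)|)$, and $\E[|\cC|;|\cC|<\infty]\le e^{-\gamma}$. By \eqref{eq.Russo} and \eqref{eq.Russo2},
\[
\beta,\ \beta_2\le2\lambda(1-p)^{-2}e^{-\gamma}\le Ce^{-c\lambda}.
\]
Since $\rho\ge1$ and $\theta\to1$, the first part of \eqref{eq.goal} follows.

The bounds \eqref{eq.NW} and \eqref{eq.CS} hold for all $p$. If $p\ge\frac12$, then $M\le4dA\le4\lambda A$. If $p<\frac12$, then by \eqref{eq.cut} and \eqref{eq.flip},
\[
M\le\sum_{f\ni0}\E\Big[\one\{f\text{ is live}\}\Big(2\sum_{e\ni0}|J(\a_f)(e)|^2+2g_f\Big)\Big]\le8\lambda A+4\rho A.
\]
In both cases $\rho-1\ge1/(2\lambda+\rho)$. Thus $\rho-1\ge1/(2\lambda+2)$, which eventually exceeds $\beta_2$. This completes the proof of \eqref{eq.goal}. Monotonicity up to $p=1$ follows by continuity.
\end{proof}

\appendix
\section{Index of notation}
\begin{itemize}
\item[--] $\lambda,\mu,\eps$; live edge; $G,G^e,G_T$; $\langle\cdot\rangle$: Section~2.1.
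\item[--] $\D,\tau,\chi,\varphi_q,N$: Section~2.2.
\item[--] $A,A_{\kappa,T},\Phi_T,J,J_T,R_e,g_e$: Section~2.3.
\item[--] $\Lambda,n,m,r,\pi_\ell$; negligible, moderate: Section~2.4.
\item[--] short edge, link, blob, tame; $U,\Theta$: Section~5.2.
\item[--] $\cE_v,\Sigma_v,X_v$ and their averages $\sF,\sS,\sX$: Section~6.
\end{itemize}

\end{document}
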